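\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Localization of interfaces in the dilute Ising model]{Localization of interfaces in the dilute Ising model. Pinning of the Wulff crystal.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Ising model on $\Z^d$, $d\ge3$, with independent random ferromagnetic couplings, in a box where the two phases are forced to coexist by an arbitrary boundary condition or by a constraint on the magnetization. We prove that the disorder freezes the interface on the scale of the lattice: two independent samples of the quenched measure have their interfaces within distance $r$ of each other, except on a fraction of the area that tends to $0$ as $r\to\infty$, uniformly in the volume. This holds for every non-degenerate law of the couplings and almost every inverse temperature above the slab percolation threshold. Under weak mixing the fraction is $O(r^{1-d/2})$. As a consequence, the Wulff crystal occupies a single position, which is determined by the couplings.
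\end{abstract}

\maketitle
\tableofcontents

The Wulff construction predicts the shape of a droplet of one phase immersed in another. It was derived from the Ising model by Dobrushin, Koteck\'y and Shlosman \cite{DKS} in the plane, and by Bodineau \cite{Bo} and Cerf and Pisztora \cite{CP} in higher dimensions. Wouts \cite{W1,W2} extended it to random ferromagnetic couplings. All these theorems identify the droplet only up to a translation, and in random media only at a resolution comparable to its size.

Random couplings are expected to do much more. According to \cite{HH,FH}, an interface in a random ferromagnet is governed by a zero temperature fixed point. It lies in a valley of the random landscape, which may be very rough, and thermal noise typically moves it by a few lattice spacings only. Wouts pointed to the expected \emph{localization} of the crystal, and proved a statement of this kind for averaged Gibbs measures, under which the couplings adapt to the droplet \cite[Theorem 1.21]{W2}.

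For quenched measures, the results we know of are of two types. The first concerns directed polymers, which are one-dimensional \cite{CH,CSY,BC}. The second is the rigidity of an interface parallel to a coordinate hyperplane, for weak disorder and $d\ge4$. It was proved for solid-on-solid models at low temperature \cite{BK1} and for ground states \cite{BGP}. In three dimensions disorder is expected to destroy rigidity, see \cite{BK2}.

In this paper we prove localization under the quenched measure in every dimension $d\ge3$. We make no assumption on the strength of the disorder or on the shape of the interface, and the temperature need not be low. The theorem does not say that the interface is flat. It says that the couplings determine where the interface is, up to a microscopic distance. In particular, tilted interfaces in three dimensions have tight thermal fluctuations. With constant couplings they should instead fluctuate like a Gaussian free field, see \cite{LL} for recent work.

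Section \ref{s1} describes the model and the results. Section \ref{s2} studies the geometry of the interface and Section \ref{s3} the energy of the pure phases. Localization is proved in Section \ref{s4} and applied to the Wulff crystal in Section \ref{s5}.

\section{The model and our main results}\label{s1}

\subsection{The dilute Ising model}
Throughout, $d\ge3$. Distances and diameters refer to the supremum norm, and $B_r(x)$ is the set of sites within distance $r$ of $x$. Two sites at distance $1$ are \emph{$*$-adjacent}. Without a star, connectedness refers to nearest neighbors. We write $E(B)$ for the set of edges with both endpoints in $B$. We let $\Lambda=\{1,\dots,N\}^d$ and call $\bar E$ the set of edges with at least one endpoint in $\Lambda$.

Under $\PP$ the couplings $J_e\in[0,1]$ are independent, identically distributed and \emph{not almost surely constant}. Given $\eta\in\{\pm1\}^{\Lambda^c}$ and $\beta>0$, the measure $\mu^{J,\eta}_\Lambda$ gives to each spin configuration $\sigma$ equal to $\eta$ outside $\Lambda$ a probability proportional to
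\[
\exp\Big(\frac\beta2\sum_{e=\{x,y\}\in\bar E}J_e\sigma_x\sigma_y\Big).
\]
We put $m_\Lambda=N^{-d}\sum_{x\in\Lambda}\sigma_x$ and denote by $m_\beta$ the spontaneous magnetization, averaged over the couplings.

\subsection{The Fortuin--Kasteleyn representation and the interface}
Let $y_e=e^{\beta J_e}-1$. The Edwards--Sokal measure $\Psi$ is a law on pairs $(\sigma,\omega)$, where $\omega\in\{0,1\}^{\bar E}$ and every open edge ($\omega_e=1$) joins equal spins. It is proportional to $\prod_e y_e^{\omega_e}$, and its first marginal is $\mu^{J,\eta}_\Lambda$. Connected components of open edges are called \emph{clusters}.

For a box $B$ we write $\Phi^\pi_B$ for the random-cluster measure on $E(B)$ with edge weights $y_e$, cluster weight $2$ and boundary condition $\pi$. The free and wired measures are $\Phi^0_B$ and $\Phi^1_B$. We use without comment the FKG inequality, the DLR equation, the monotonicity in $\pi$, and the fact that each edge is closed with conditional probability at least $e^{-\beta}$.

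As in \cite{W2}, $\hat\beta_c$ is the threshold for slab percolation. It is the infimum of the $\beta$ such that, for some $H$, the averaged connection probabilities of the free measure in $\{1,\dots,n\}^{d-1}\times\{1,\dots,H\}$ are bounded below uniformly in $n$. It is finite as soon as the edges with $J_e>0$ are supercritical. We call $\mathcal N$ the set of $\beta$ at which the averaged free and wired infinite volume measures differ. It is at most countable \cite[Theorem 2.3]{W1}.

For an integer $K$ and $i\in\Z^d$, consider the block $\Delta_i=Ki+\{1,\dots,K\}^d$ and its enlargement $\Delta_i'=\bigcup_{\|j-i\|\le2}\Delta_j$. The block is \emph{good} if $\Delta_i'\subset\Lambda$ and
\begin{enumerate}[i.]
\item $\Delta_i$ contains an open path of diameter at least $K/2$;
\item any two open paths of diameter at least $K/2$ in $\bigcup_{\|j-i\|\le1}\Delta_j$ are connected inside $\Delta'_i$.
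\end{enumerate}
All other blocks are \emph{bad}.

For $\beta>\hat\beta_c$, Theorem 2.1 of \cite{W1} says the following. Consider the event that a cube of large side $n$ has a crossing cluster and no other cluster of diameter at least $l$, where $C\log n\le l\le n$. The $\E$-average of the infimum of its probability over boundary conditions is at least $1-e^{-cl}$. Hence
\begin{equation}\label{cg}
\lim_{K\to\infty}\E\sup_\pi\Phi^\pi_{\Delta'_0}(\text{i or ii fails})=0 .
\end{equation}

\begin{definition}
For $k\ge1$, let $\Gamma_k$ be the set of sites of $\Lambda$ whose block belongs to a $*$-connected component of bad blocks of diameter at least $k$, measured in block indices. With $\ell=\lceil(\log N)^2\rceil$, the \emph{interface} is $\Gamma=\Gamma_{3\ell}$.
\end{definition}

This is the notion of interface that goes with Pisztora's coarse graining \cite{Pi}. It contains by convention the inner boundary of $\Lambda$. We will see that $\Gamma$ separates the long plus clusters from the long minus clusters (Lemma \ref{sep}) and that $|\Gamma|=O(N^{d-1})$ (Lemma \ref{size}). Away from the boundary, both phases are present near almost all its points (Proposition \ref{dens}).

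\subsection{Localization of interfaces}
Let $\eta=\eta_N$ be any deterministic sequence of boundary conditions and let $m\in(-m_\beta,1]$. We study the quenched measure
\[
\nu=\Psi(\,\cdot\mid m_\Lambda\le m).
\]
The choice $m=1$ means no conditioning. It covers, for instance, Dobrushin boundary conditions in any direction.

Let $\Gamma$ and $\Gamma'$ be the interfaces of two \emph{replicas}, that is, of two independent samples of $\nu$ with the same couplings. We set
\[
P_N(r)=\frac1{N^{d-1}}\,\E\,\nu\otimes\nu\Big(\big|\{x\in\Gamma:\dist(x,\Gamma')>r\}\big|\Big).
\]

\begin{theorem}\label{main}
For Lebesgue-almost every $\beta>\hat\beta_c$ and every large enough $K$, whatever $m\in(-m_\beta,1]$ and $(\eta_N)$,
\[
\lim_{r\to\infty}\limsup_{N\to\infty}P_N(r)=0 .
\]
\end{theorem}

The exceptional temperatures come only from a lack of mixing estimates in the pure phases. Say that \emph{weak mixing} holds if, for some $c,C>0$, all $n$ and every edge $e$ at the origin,
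\begin{equation}\label{wm}
\E\big[\Phi^1_{B_n(0)}(\omega_e)-\Phi^0_{B_n(0)}(\omega_e)\big]\le Ce^{-cn}.
\end{equation}
This is classical when the couplings are bounded away from $0$ and $\beta$ is large, because $e$ is then surrounded by a connected open surface with probability exponentially close to $1$.

\begin{theorem}\label{rate}
If $\beta>\hat\beta_c$ satisfies \eqref{wm}, then for $K$ large enough and all $m$ and $(\eta_N)$ as above there is $C<\infty$ such that
\[
\limsup_{N\to\infty}P_N(r)\le C\,r^{1-d/2}\qquad\text{for all }r\ge1 .
\]
\end{theorem}

\subsection{Pinning of the Wulff crystal}
Let $\W^q$ be the Wulff crystal of unit volume associated with the quenched surface tension of \cite{W2}. It is convex and symmetric about the origin. Fix $0<\alpha<1/\diam\W^q$ and put
\[
\W=\alpha\W^q,\qquad \mathcal T=\{z:z+\W\subset[0,1]^d\}.
\]
Let $\chi_U$ equal $-1$ on $U$ and $+1$ elsewhere. Let $\mathcal M_h:[0,1]^d\to[-1,1]$ be the rescaled profile obtained by averaging the spins over blocks of side $h$.

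Take $\eta\equiv+1$ and $m=(1-2\alpha^d)m_\beta$. For $\beta>\hat\beta_c$ with $\beta\notin\mathcal N$, Theorem 1.16 of \cite{W2} states that for all $\varepsilon>0$ and all large $h$,
\begin{equation}\label{wulff}
\nu\Big(\inf_{z\in\mathcal T}\big\|\mathcal M_h/m_\beta-\chi_{z+\W}\big\|_{L^1}\le\varepsilon\Big)\longrightarrow1\quad\text{in $\PP$-probability.}
\end{equation}
We remove the infimum.

\begin{theorem}\label{pin}
Let $\beta>\hat\beta_c$ lie outside a Lebesgue-null set, or satisfy \eqref{wm}. There are points $z_N(J)\in\mathcal T$, which depend only on the couplings, such that for all $\varepsilon>0$ and all large $h$,
\[
\nu\Big(\big\|\mathcal M_h/m_\beta-\chi_{z_N(J)+\W}\big\|_{L^1}\le\varepsilon\Big)\longrightarrow1\quad\text{in $\PP$-probability.}
\]
\end{theorem}

\subsection{The method and its limits}
An interface that crosses a cube of side $w$ lowers the number of open edges there by an amount of order $w^{d-1}$. Suppose that one replica crosses the cube and the other does not. An integration by parts then shows that the presence of the interface is correlated, to this order, with the sum of the couplings in the cube. But this sum has fluctuations $w^{d/2}\ll w^{d-1}$, and the interface has only a bounded entropy per cube with which to select atypical values.

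Integration by parts is a standard way to study overlaps of polymers \cite{CH,BC}. The comparison of $w^{d/2}$ with the response of a cube is the one used in \cite{CCFS,AW}. Integrating over $\beta$ to obtain estimates at almost every temperature is an idea we take from \cite[Theorem 1.8]{W2}.

We do not treat $d=2$, where the two orders coincide, nor $\beta\le\hat\beta_c$, and Theorem \ref{main} comes with no rate. For constant couplings \eqref{wm} holds throughout the ordered phase \cite{DGR}. Its extension to random couplings would remove the null set, and we do not prove it.

\section{Geometry of the interface}\label{s2}

From now on $\beta>\hat\beta_c$ and $\beta\notin\mathcal N$. Constants $c,C$ may depend on $d,\PP,\beta,m$ and $K$. The scales $w,W,M$ are large integers that stay fixed as $N\to\infty$. For a function $G$ of the couplings and of one or two replicas we write
\[
\langle G\rangle=\limsup_{N\to\infty}N^{1-d}\,\E\,\nu\otimes\nu(G).
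\]
All the estimates below also hold along any subsequence of values of $N$. Primes refer to the second replica, and $\|\cdot\|_p$ is the norm of $L^p(\PP)$. We put
\[
\rho(x)=\dist(x,\Gamma),\qquad \U_r=\{x\in\Lambda:\rho(x)\le r\}.
\]

\subsection{Separation and size}
A cluster is \emph{$k$-long} if it meets $\Lambda^c$ or has diameter at least $Kk$. It is \emph{long} if it is $3\ell$-long.

\begin{lemma}\label{sep}
A connected subset of $\Lambda\setminus\Gamma_k$ meets at most one $k$-long cluster. If a cube $B\subset\Lambda$ contains at least $v$ sites of $k$-long clusters of each sign, then $v\le C|\Gamma_k\cap B|^{d/(d-1)}$.
\end{lemma}

\begin{proof}
To a good block we attach the cluster that contains the path in condition i. By condition ii, adjacent good blocks have the same cluster, and no other $k$-long cluster meets the block.

Let $U$ be the set of indices of the blocks that meet the given connected set. Each bad component $A$ that meets $U$ has diameter less than $k$. Let $\bar A$ be the complement of the infinite component of $\Z^d\setminus A$. The \emph{shell} of $A$ is the set of indices outside $\bar A$ that are $*$-adjacent to $\bar A$. It consists of good blocks and it is connected, see \cite[Lemma 2.23]{Ke} or \cite{Ti}. So a single cluster is attached to it.

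If the shell of $A$ meets another such set $\bar A'$, then it lies in $\bar A'$, since it is connected and avoids $A'$. In that case $\bar A\subsetneq\bar A'$. Therefore the maximal sets $\bar A$ are disjoint, and their shells meet none of them.

To each $i\in U$ in a maximal $\bar A$, assign the cluster of the shell of $A$. The other $i\in U$ are good, and we assign to them their own cluster. Adjacent indices receive the same cluster, so the assignment is constant on $U$. A $k$-long cluster that meets a block of $\bar A$ must leave $\bar A$, hence it meets the shell. This proves the first claim.

For the second claim, let $S=|\Gamma_k\cap B|$. Let $P$ be the union of the components of $B\setminus\Gamma_k$ that meet a $k$-long plus cluster. Then $|P|\ge v-S$ and $|B\setminus P|\ge v$, while at most $2dS$ edges join $P$ to $B\setminus P$. The isoperimetric inequality in the cube concludes.
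\end{proof}

Blocks whose indices are congruent modulo $5$ have disjoint enlargements. So \eqref{cg} and the independence of the couplings give, for any set $A$ of blocks with enlargements in a box $B\subset\Lambda$,
\begin{equation}\label{pb}
\E\sup_\pi\Phi^\pi_B(\text{all blocks of $A$ are bad})\le p^{|A|},
\end{equation}
where $p\to0$ as $K\to\infty$.

Consider only the blocks with enlargement in $B$. Let $\Xi_k(B)$ be the number of those that belong to a $*$-connected set of at least $k$ bad ones. Let $\mathcal H_k(B)$ be the event that some $*$-connected set of at least $k$ of them has more than half of its blocks bad. For $K$ large enough and $|B|\le e^k$,
\begin{equation}\label{peierls}
\E\sup_\pi\Phi_B^\pi\big(e^{\Xi_k(B)}-1\big)\le2|B|e^{-k},\qquad
\E\sup_\pi\Phi_B^\pi\big(\mathcal H_k(B)\big)\le|B|e^{-k}.
\end{equation}
Indeed, there are at most $|B|c_d^n$ $*$-connected sets $A$ of $n$ blocks. Summing \eqref{pb} over non-empty families of disjoint such sets with $|A|\ge k$ bounds the first quantity by $\exp(\sum_A(ep)^{|A|})-1$. The second is at most $\sum_A(2\sqrt p)^{|A|}$.

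\begin{lemma}\label{size}
For $N$ large and every event $\mathcal A$,
\begin{equation}\label{transfer}
\E\nu(\mathcal A)\le e^{CN^{d-1}}\E\Psi(\mathcal A)+e^{-c\sqrt N}.
\end{equation}
Moreover $\E\nu(|\Gamma_\ell|>CN^{d-1})\le2e^{-c\sqrt N}$, and the event
\[
\mathcal S=\Big\{\sum_{x\in\Lambda}\sigma_x>mN^d-N^{1/4}\Big\}
\]
satisfies $\E\nu(\mathcal S)\to0$.
\end{lemma}

\begin{proof}
Let $U=(\varepsilon,1-\varepsilon)^d$. By Propositions 4.8 and 4.9 of \cite{W2}, for a suitable $h$ and outside an event of $\PP$-probability $e^{-c\sqrt N}$, the profile $\mathcal M_h/m_\beta$ is $\varepsilon$-close to $\chi_U$ with $\mu^{J,+}_\Lambda$-probability at least $e^{-CN^{d-1}}$. For small $\varepsilon$ this closeness implies $m_\Lambda\le m$. A change of boundary condition costs a factor $e^{CN^{d-1}}$, and \eqref{transfer} follows.

The law of $\omega$ under $\Psi$ has density at most $e^{CN^{d-1}}$ with respect to the wired measure. The blocks of $\Gamma_\ell$ form $*$-connected sets of at least $\ell$ blocks, and at most $CN^{d-1}$ of them have an enlargement that leaves $\Lambda$. The expansion used for \eqref{peierls} therefore gives
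\[
\E\Psi\big(\exp(K^{-d}|\Gamma_\ell|)\big)\le e^{CN^{d-1}}.
\]
With \eqref{transfer} this is the second claim.

For the third, let $n$ be the number of sites of $\Lambda$ that are isolated in $\omega$, and let $n^+$ be the number of those with spin $+1$. Under $\Psi$, the event $n<cN^d$ has probability at most $e^{-cN^d}$. The event $n^+<n/2-N^{d-1/3}$ has probability at most $\exp(-2N^{d-2/3})$. By \eqref{transfer} both can be ignored.

Under $\nu$, given $\omega$ and the other spins, $n^+$ is binomial with parameters $(n,1/2)$, conditioned to be at most some integer $j_0$. By the above we may assume $j_0\ge n/2-N^{d-1/3}$. On $\mathcal S$ we have $n^+>j_0-N^{1/4}$. For $j_0-2N^{1/3}\le j\le n$,
\[
\binom n{j-1}\ge(1-CN^{-1/3})\binom nj.
\]
So each value above $j_0-N^{1/4}$ has conditional probability at most $CN^{-1/3}$, and $\mathcal S$ has conditional probability at most $CN^{-1/12}$.
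\end{proof}

Consider a bounded quantity, summed over the sites within a fixed distance of $\Gamma_\ell$ and multiplied by the indicator of $\mathcal S$ for either replica. By Lemma \ref{size} it contributes nothing to $\langle\cdot\rangle$. We call such terms \emph{negligible}.

\subsection{The local Gibbs property}\label{gibbs}
Let $B=B_r(x)\subset\Lambda$ with $r$ fixed. The clusters of the restriction of $\omega$ to $\bar E\setminus E(B)$ are called \emph{outer clusters}. An outer cluster is \emph{anchored} if it is not contained in $\Lambda\cap B_{\ell^2}(x)$. It is \emph{floating} if it meets $B$ and is not anchored.

Let $\mathcal F_r$ be generated by $\omega$ outside $E(B)$ and by the spins outside the floating clusters. Let $s_r^\pm(x)$ be the number of sites of $B$ in anchored clusters with spin $\pm1$, and put $s_r=\min(s_r^+,s_r^-)$. These sites are at distance exactly $r$ from $x$, and they belong to long clusters. By following their open paths outwards, and by Lemma \ref{sep},
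\begin{equation}\label{smon}
s_r(x)\ge1\ \Longrightarrow\ s_{r'}(x)\ge1\text{ for fixed }r'\ge r\text{ with }B_{r'}(x)\subset\Lambda,\text{ and }\rho(x)\le r .
\end{equation}

Under $\Psi$, given $\mathcal F_r$, the law of $\omega$ on $E(B)$ is $\Phi^\pi_B(\cdot\mid D)$. Here $\pi$ is given by the outer clusters, with all anchored ones wired together, and $D$ is the decreasing event that no two anchored clusters of opposite signs get connected. Closing the edges at the sites of the minority sign shows that
\begin{equation}\label{D}
\Phi^\pi_B(D)\ge e^{-2d\beta s_r}.
\end{equation}

The same description holds under $\nu$ on the $\mathcal F_r$-measurable event that $m_\Lambda\le m$ whatever the floating spins are. There are at most $(2\ell^2+1)^d$ floating spins, so the complement of this event is contained in $\mathcal S$. It will only produce negligible terms.

\subsection{The couplings seen from the interface}
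The interface can select favorable couplings only to a limited extent. The next lemma is a variant of the bound for greedy lattice animals \cite{CGGK}.

\begin{lemma}\label{animal}
Fix $r\ge K$ and $f>0$. Let $F_x\ge0$, $x\in\Lambda$, be uniformly bounded variables such that $F_x$ depends only on the couplings in $E(B_r(x))$ and $\|F_x\|_{2d}\le f$. Let $\U$ be the set of sites of $\Lambda$ within distance $r$ of $\Gamma$, or the analogous set for $\Gamma_\ell$. Then
\[
\Big\langle\sum_{x\in\U}F_x\Big\rangle\le Cf\,\langle|\U|\rangle ,
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Tile $\Z^d$ by cubes of side $r$. At most $C|\U|/r^d$ of them meet $\U$, and they form $*$-connected sets of at least $\ell/r$ cubes. Split the sites into their $(3r)^d$ classes modulo $3r$. Within one class the $F_x$ are independent, and each cube carries at most one of them. So it suffices to prove the following for one class, with probability $1-o(N^{-d})$: the sum over any $*$-connected set of $n\ge\ell/r$ cubes meeting $\Lambda$ is at most $Cfn$.

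For an integer $a\ge0$ we have $\PP(F_x>2^af)\le4^{-ad}$. Let $k=\lceil6e^24^{-a}n\rceil$ and suppose $k\le n$. List any $k$ cubes of the set along a tour of a spanning tree. Their successive distances add up to at most $2n$, so there are at most $N^d(6en/k)^{dk}$ possible lists. The probability that all the variables of some list exceed $2^af$ is thus at most $N^de^{-k}$.

Only boundedly many $a$ matter, since the $F_x$ are bounded, and $\ell\gg\log N$. We can therefore take a union bound over $a$ and $n$. Outside the resulting event, the sum is at most $fn+\sum_a2^{a+1}f\cdot6e^24^{-a}n$.
\end{proof}

\subsection{A density estimate}
We now show that $\Gamma$ has almost no thin parts. The proof combines De Giorgi's iteration for minimal surfaces with the idea of cutting along a small section \cite{Bo}.

\begin{proposition}\label{dens}
For all large $w$ there is a random set $\X_w$ with $\langle|\X_w|\rangle\le e^{-c\sqrt w}$ such that every $x\in\U_w\setminus\X_w$ has the following properties.
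\begin{enumerate}[i.]
\item If $B_{4w}(x)\subset\Lambda$, then $s_r(x)\ge cw^{d-1}$ for all $r\in[2w,3w]$. In particular $B_{3w}(x)$ contains at least $cw^d$ sites of long clusters of each sign.
\item $|\Gamma\cap B_{5w}(x)|\ge cw^{d-1}$.
\end{enumerate}
Consequently
\begin{equation}\label{vol}
\langle|\U_w|\rangle\le Cw .
\end{equation}
\end{proposition}

\begin{proof}
Let $k=\lfloor\sqrt w\rfloor$. Define $\X_w$ as the set of $x\in\U_w$ with $B_{4w}(x)\subset\Lambda$ for which the inequality
\begin{equation}\label{reg}
\Xi_k(B_r(x))\le2d\beta\,s_r(x)
\end{equation}
fails for some integer $r\in[w,3w]$.

\emph{Size of $\X_w$.} Let $T_x$ be the event that some $*$-connected set of bad blocks of diameter at least $\ell$ meets $B_{4w}(x)$ and has all its enlargements disjoint from $B_{3w}(x)$. This event belongs to $\mathcal F_r$ for $r\le3w$. It holds when $\rho(x)\le w$ and $N$ is large, and it implies $\dist(x,\Gamma_\ell)\le4w$.

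By \eqref{D}, the conditional probability given $\mathcal F_r$ that \eqref{reg} fails is at most
\[
F_{x,r}=\min\Big(1,\,2\sup_\pi\Phi^\pi_{B_r(x)}\big(e^{\Xi_k(B_r(x))}-1\big)\Big).
\]
Hence $\nu(x\in\X_w)\le\nu(T_x)\sum_rF_{x,r}$, up to negligible terms. By \eqref{peierls} we have $\|F_{x,r}\|_{2d}\le(Cw^de^{-k})^{1/2d}$. Lemmas \ref{animal} and \ref{size} now give the bound on $\langle|\X_w|\rangle$.

\emph{Proof of i.} Let $g=K(k+2)$. Then $|\Gamma_k\cap B_{r-g}(x)|\le K^d\,\Xi_k(B_r(x))$. By \eqref{reg} and Lemma \ref{sep}, one of the two signs has at most $C_1s_r^{d/(d-1)}$ sites of long clusters in $B_{r-g}(x)$.

Suppose $s_r\ge1$, and consider the $\lceil2C_1s_r^{1/(d-1)}\rceil$ largest integers not exceeding $r-g$. The sites counted at different radii are distinct, so one of these integers $r'$ satisfies $s_{r'}\le s_r/2$.

Assume now that $s_{r_0}<\varepsilon w^{d-1}$ for some $r_0\in[2w,3w]$, and iterate this step from $r_0$. After $O(\log w)$ steps we reach a radius $r$ with $s_r=0$. The total decrease of the radius is at most $C\varepsilon^{1/(d-1)}w+Cg\log w$, which is less than $w/2$ for $\varepsilon$ small and $w$ large. By \eqref{reg}, $\Gamma_k$ does not meet $B_w(x)$. This contradicts $x\in\U_w$, since $\Gamma\subset\Gamma_k$.

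\emph{Proof of ii and \eqref{vol}.} If $B_{4w}(x)\subset\Lambda$, point ii follows from point i and Lemma \ref{sep}. Otherwise it holds because $\Gamma$ contains the inner boundary of $\Lambda$. Counting pairs then gives $|\U_w|\le|\X_w|+Cw|\Gamma|$.
\end{proof}

\subsection{Flatness at large scales}
The next statement is a counterpart of the blow-up theorem for sets of finite perimeter. A \emph{slab} is the region between two parallel hyperplanes.

\begin{proposition}\label{flat}
Every sequence of values of $N$ has a subsequence along which the following holds. Let $w\to\infty$ and $20w\le M=O(w)$, and tile $\Z^d$ by cubes $Q$ of side $M$. There is a random set $\mathcal Z\subset\U_{2w}$ with $\langle|\mathcal Z|\rangle=o(w)$ such that, for every $Q$, the set
\[
\{x\in Q\cap\U_{2w}\setminus\mathcal Z:\ B_{8w}(x)\subset\Lambda\}
\]
lies in a slab of thickness $14dw$.
\end{proposition}

\begin{proof}
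By Lemma \ref{sep} there is a function $\chi:\Lambda\to\{\pm1\}$ that equals $\sigma$ on long clusters and is constant on each component of $\Lambda\setminus\Gamma$. Extend it by $+1$ outside $\Lambda$ and regard it as a piecewise constant function on $\mathbb R^d$. Its total variation is at most $C|\Gamma|$.

Let $u_t$ be the convolution of $\chi$ with the Gaussian density of variance $t$. Choose the subsequence so that
\[
T(t)=\lim_NN^{1-d}\,\E\nu\Big(\int|\nabla u_t|\Big)
\]
exists for all integers $t\ge1$, where $|\cdot|$ is the Euclidean norm. The function $T$ is bounded and non-increasing, so $T(w)-T(w+M^2)\to0$.

Put $u=u_w$. Let $Q^*$ be the Euclidean ball of radius $dM$ with the same center as $Q$, and let $n$ be a unit vector in the direction of $\int_{Q^*}\nabla u$. Define
\[
\mathcal E_Q=\int_{Q^*}\big(|\nabla u|-n\cdot\nabla u\big).
\]
The quantity $\int f|\nabla u|-|\int f\nabla u|$ is non-decreasing in the weight $f\ge0$. A Gaussian density of variance $M^2$ centered in $Q$ is at least $cM^{-d}$ on $Q^*$. Integrating over its center, we get
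\[
\sum_Q\mathcal E_Q\le C\Big(\int|\nabla u_w|-\int|\nabla u_{w+M^2}|\Big).
\]
Let $G_Q=\big|\nabla u-|\nabla u|\,n\big|$, so that $G_Q^2=2|\nabla u|(|\nabla u|-n\cdot\nabla u)$. The Cauchy--Schwarz inequality gives $\langle\sum_Q\int_{Q^*}G_Q\rangle=o(1)$. We also have $\langle\int|u-\chi|\rangle\le C\sqrt w$.

If $(z-y)\cdot n\ge0$, then $u(y)-u(z)\le|z-y|\int_0^1G_Q(y+t(z-y))\,dt$. Integrating as in the proof of the Poincar\'e inequality on a convex set,
\[
O_Q:=\iint_{\substack{y,z\in Q^*\\(z-y)\cdot n\ge0}}(\chi(y)-\chi(z))_+\,dy\,dz
\le CM^d\int_{Q^*}\big(MG_Q+|u-\chi|\big).
\]
Therefore $\langle\sum_QO_Q\rangle=o(w^{d+1})$.

Suppose that $Q$ contains two sites $x,x'$ of $\U_{2w}\setminus\X_{2w}$, both at distance more than $8w$ from $\Lambda^c$, with $(x'-x)\cdot n>14dw$. Then $O_Q\ge cw^{2d}$ by point i of Proposition \ref{dens}. So the total volume $v$ of such cubes satisfies $\langle v\rangle=o(w)$. We take for $\mathcal Z$ the union of $\X_{2w}$ and of the sites of $\U_{2w}$ in these cubes.
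\end{proof}

\section{The energy of the pure phases}\label{s3}

We have to detect a deficit of order $w^{d-1}$ in the number of open edges of a cube of side $w$. For this we need to control thermal fluctuations and boundary effects. Given $w$ and $x$, let $H$ be the number of open edges in $E(B_{w/2}(x))$. For $r\ge w$ put
\[
Y_r(x)=\Phi^1_{B_r(x)}(H)-\Phi^0_{B_r(x)}(H),\qquad
V_r(x)=\Var_{\Phi^1_{B_r(x)}}(H)+\Var_{\Phi^0_{B_r(x)}}(H).
\]
Note that $Y_r$ is non-negative and non-increasing in $r$.

\subsection{Under weak mixing}
\begin{lemma}\label{mix}
Assume \eqref{wm}. Then $\|Y_w\|_{2d}\le Ce^{-cw}$, and $\|\sqrt{V_r}\|_{2d}\le Cw^{d/2}$ for all $r\ge w$.
\end{lemma}

\begin{proof}
Let $a_e(n)\in[0,1]$ be the difference between the wired and free probabilities that $e$ is open, in the cube of radius $n$ around an endpoint of $e$. By \eqref{wm}, $\|a_e(n)\|_{2d}\le Ce^{-cn}$. We have $Y_w\le\sum_ea_e(w/4)$, where $e$ runs over $E(B_{w/2})$. Two such edges $e,f$ at distance $n\ge8$ have covariance at most $a_e(n/4)$. Summing gives both claims.
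\end{proof}

\subsection{At almost every temperature}
\begin{proposition}\label{ae}
For almost every $\beta$ there is $C<\infty$ with the following property. For arbitrarily large integers $A$ there is a sequence of pairs $(w,W)$, with $w\to\infty$ and $W/w\to A$, along which
\[
\|Y_w\|_{4d}\le Cw^{d-1},\qquad \E Y_W\le\frac CA\,w^{d-1},\qquad \big\|\sqrt{V_w+V_W}\big\|_{2d}=o(w^{d-1}).
\]
\end{proposition}

\begin{proof}
For a cube $Q$ of side $n$, define $Y(Q)$ and $V(Q)$ as above, with the measures $\Phi^0_Q,\Phi^1_Q$ and with the number $H_Q$ of all open edges of $Q$. By monotonicity and FKG, $Y_r\le Y(B_r)$ and $V_r\le V(B_r)$.

\emph{First moments.} When $J_e>0$ we have $\partial_\beta\log y_e\ge1/\beta$. If $Z^1$ and $Z^0$ are the wired and free partition functions of $Q$, it follows that
\[
\partial_\beta\log\frac{Z^1}{Z^0}\ge\frac{Y(Q)}\beta,\qquad
\partial_\beta\big(\Phi^0_Q(H_Q)+\Phi^1_Q(H_Q)\big)\ge\frac{V(Q)}\beta .
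\]
Since $|\log(Z^1/Z^0)|\le Cn^{d-1}$, we get for every $b<\infty$
\begin{equation}\label{int}
\int_0^bY(Q)\,d\beta\le Cbn^{d-1},\qquad\int_0^bV(Q)\,d\beta\le Cbn^d .
\end{equation}

\emph{Higher moments.} Cut a cube $Q$ of side $kn$ into $k^d$ cubes $Q_i$ of side $n$. At most $R=dk^dn^{d-1}$ edges lie between them. On the other edges, $\Phi^0_Q$ and $\Phi^1_Q$ are stochastically between the product of the free measures and the product of the wired measures. We bound separately the positive and negative parts of $H_Q-\sum_i\Phi^0_{Q_i}(H_{Q_i})$ and obtain
\[
Y(Q)+\sqrt{V(Q)}\le C\Big(\sum_iY(Q_i)+\Big(\sum_iV(Q_i)\Big)^{1/2}+R\Big).
\]

Let $a(n)=n^{1-d}\|Y(Q_1)+\sqrt{V(Q_1)}\|_{4d}$. The $Y(Q_i)$ are independent, so the Marcinkiewicz--Zygmund inequality gives
\[
a(kn)\le C_2k^{1-d/2}a(n)+C_2k\big(1+n^{1-d}\,\E Y(Q_1)\big),
\]
where $C_2$ depends only on $d$. As $d\ge3$, we can fix an odd $k\ge3$ with $C_2k^{1-d/2}\le1/2$. Put
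\[
q_j=a(k^j)+k^{-jd}\,\E V(\{1,\dots,k^j\}^d).
\]
By \eqref{int} and induction, $\sup_j\int_0^bq_j\,d\beta<\infty$.

\emph{Choice of scales.} By Fatou's lemma, $\liminf_n\frac1n\sum_{j\le n}q_j<\infty$ for almost every $\beta$. For such a $\beta$ there is $C$ such that, for each $i\ge2$, infinitely many $j$ satisfy $q_j+q_{j+i-1}+q_{j+i}\le C$. Take
\[
A=k^i,\qquad 2w+1=k^j,\qquad 2W+1=k^{j+i}.
\]
The first claim is immediate. The third follows by interpolation between the bounds $O(w^{d/2})$ in $L^2$ and $O(w^{d-1})$ in $L^{4d}$.

For the second, let $Q$ have side $k^{j+i-1}$. Let $e\in E(B_{w/2})$ and let $f\in E(Q)$ be parallel to $e$. The translation that sends $f$ to $e$ maps $Q$ into $B_W$. So the contribution of $e$ to $\E Y_W$ is at most that of $f$ to $\E Y(Q)$. Averaging over $f$ gives $\E Y_W\le Cw^d\,\E Y(Q)/|Q|\le Cw^d/W$.
\end{proof}

\section{Localization}\label{s4}

\subsection{Integration by parts}
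The following identity holds for every law of the couplings, including Bernoulli dilution.

\begin{lemma}\label{ibp}
Let $c_0=\frac\beta2e^{-2\beta}\Var(J_e)>0$. There are functions $c_e(J)\in[c_0,e^\beta]$ such that, for every function $b$ of $(\sigma,\omega)$ that does not depend on $J$,
\[
\E\big[(J_e-\E J_e)\,\nu(b)\big]=\E\big[c_e\Cov_\nu(\omega_e,b)\big].
\]
\end{lemma}

\begin{proof}
Fix the other couplings. As a function of $y=y_e$,
\[
\nu(b)=F(y)=\frac{A_0+yA_1}{Z_0+yZ_1},
\]
where the indices refer to the value of $\omega_e$. We have $0\le Z_1\le Z_0$, because closing an edge preserves the constraints. A direct computation gives
\[
y\,\big(F(y)-F(\tilde y)\big)=(y-\tilde y)\,\frac{Z_0+yZ_1}{Z_0+\tilde yZ_1}\,\Cov_\nu(\omega_e,b).
\]
Let $\tilde J_e$ be an independent copy of $J_e$, with weight $\tilde y$. By symmetry, and with $0/0=0$,
\begin{align*}
\E\big[(J_e-\E J_e)F(y)\big]&=\tfrac12\,\E\big[(J_e-\tilde J_e)(F(y)-F(\tilde y))\big]\\
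&=\E\Big[(J_e-\tilde J_e)(F(y)-F(\tilde y))\frac y{y+\tilde y}\Big].
\end{align*}
So the identity holds when $c_e$ is the average over $\tilde J_e$ of
\[
\frac{(J_e-\tilde J_e)(y-\tilde y)}{y+\tilde y}\cdot\frac{Z_0+yZ_1}{Z_0+\tilde yZ_1}.
\]
The first factor lies between $\frac\beta2e^{-\beta}(J_e-\tilde J_e)^2$ and $1$. The second lies between $e^{-\beta}$ and $e^\beta$.
\end{proof}

\subsection{The main inequality}
Let $W\ge4w$ and $\Lambda^\circ=\{x:B_{4W}(x)\subset\Lambda\}$. For $x\in\Lambda^\circ$ put
\[
b_x=\min\big(1,(2-\rho(x)/w)_+\big).
\]
The boundary effects are collected in the two sums
\[
R_1=\sum_{x\in\Lambda^\circ\cap\,\U_{2w}}Y_W(x),\qquad
R_2=\sum_{x\in\Lambda^\circ}(b_x-b'_x)_+\1_{\{\rho'(x)\le W\}}Y_w(x).
\]

\begin{proposition}\label{master}
For $w$ large and $W\ge4w$,
\[
cw^d\limsup_NP_N(5W)\le w^{d/2+1}+W\big\|\sqrt{V_w+V_W}\big\|_{2d}+We^{-c\sqrt w}+\langle R_1\rangle+\langle R_2\rangle .
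\]
\end{proposition}

\begin{proof}
For $x\in\Lambda^\circ$, with sums over $e\in E(B_{w/2}(x))$, let
\[
X_x=\sum_ec_e\,\omega_e,\qquad Z_x=\sum_e(J_e-\E J_e).
\]
Lemma \ref{ibp} reads
\[
\E\,\nu\otimes\nu\big((b_x-b'_x)_+(X'_x-X_x)\big)=-\E\big[Z_x\,\nu(b_x)\big].
\]
Since $\|Z_x\|_{2d}\le Cw^{d/2}$, Lemma \ref{animal} and \eqref{vol} give
\begin{equation}\label{upper}
\Big\langle\sum_{x\in\Lambda^\circ}(b_x-b'_x)_+(X'_x-X_x)\Big\rangle\le Cw^{d/2+1}.
\end{equation}
It remains to bound $X'_x-X_x$ from below. We drop $x$ from the notation. We put $\bar X=\Phi^1_{B_W}(X)$, $k=\lfloor\sqrt w\rfloor$ and $\Xi=\Xi_k(B_{w/2})$.

\emph{The first replica.} By Section \ref{gibbs} and FKG, the conditional law of $\omega$ in $B_W$ given $\mathcal F_W$ is dominated by $\Phi^1_{B_W}$. Couple it with a configuration $\tilde\omega\ge\omega$ of law $\Phi^1_{B_W}$.

If $\tilde\omega\notin\mathcal H_k(B_{w/2})$, then at least $\Xi(\omega)/2$ blocks with enlargement in $B_{w/2}$ are bad for $\omega$ and good for $\tilde\omega$. The two configurations differ in each of these enlargements. So, with $c_1=c_0/(2\cdot5^d)$,
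\[
X(\omega)+c_1\Xi(\omega)\le X(\tilde\omega)+Cw^d\,\1_{\{\tilde\omega\in\mathcal H_k(B_{w/2})\}} .
\]
By FKG, the variance of $X$ is at most $e^{2\beta}$ times that of $H$. Hence the conditional mean of $U=(X+c_1\Xi-\bar X)_+$ is at most
\[
F=e^\beta\sqrt{V_W}+Cw^d\,\Phi^1_{B_W}\big(\mathcal H_k(B_{w/2})\big).
\]

Suppose $b>0$ and $x\notin\X_{2w}$. Then $s_W\ge1$, by Proposition \ref{dens} and \eqref{smon}. The event $\{s_W\ge1\}$ belongs to $\mathcal F_W$ and implies $\rho\le W$. Up to negligible terms we thus have
\[
\nu(bU)\le F\,\nu(\rho\le W)+Cw^d\,\nu(x\in\X_{2w}).
\]
Lemma \ref{animal}, \eqref{vol} and \eqref{peierls} yield
\begin{equation}\label{first}
\Big\langle\sum_xb_xU_x\Big\rangle\le CW\big\|\sqrt{V_W}\big\|_{2d}+We^{-c\sqrt w}.
\end{equation}

\emph{The second replica.} For $r\in\{w,W\}$ let
\[
U'_r=\1_{\{\rho'>r\}}\big(\Phi^0_{B_r}(X)-X'\big)_+ .
\]
If $\rho'>r$, then $s'_r=0$. On the latter event the conditional law in $B_r$ is some $\Phi^\pi_{B_r}$, which dominates $\Phi^0_{B_r}$. So $\nu(U'_r)\le e^\beta\sqrt{V_r}+Cw^d\nu(\mathcal S)$, and as before
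\begin{equation}\label{second}
\Big\langle\sum_xb_x\,(U'_w+U'_W)\Big\rangle\le CW\big\|\sqrt{V_w+V_W}\big\|_{2d}.
\end{equation}

\emph{Conclusion.} Suppose $b>b'$, so that $\rho'>w$. If $\rho'>W$, then $\bar X-X'\le e^\beta Y_W+U'_W$. Otherwise we use $\bar X\le\Phi^1_{B_w}(X)$ and get $\bar X-X'\le e^\beta Y_w+U'_w$. In both cases
\[
c_1\Xi\le(X'-X)+U+U'_w+U'_W+e^\beta Y_W+e^\beta\1_{\{\rho'\le W\}}Y_w .
\]
Multiply by $(b-b')_+$ and sum over $x\in\Lambda^\circ$. The right-hand side is controlled by \eqref{upper}, \eqref{first}, \eqref{second}, $R_1$ and $R_2$.

For the left-hand side, note that $\Xi_x\ge K^{-d}|\Gamma\cap B_{w/4}(x)|$. Let $y\in\Gamma$ satisfy $\rho'(y)>5W$. Since $\Gamma'$ contains the inner boundary of $\Lambda$, every $x\in B_{w/4}(y)$ belongs to $\Lambda^\circ$, and it has $b_x=1$ and $b'_x=0$. The left-hand side is therefore at least $cw^d$ times the number of such $y$.
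\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{rate}}

\begin{proof}[Proof (Theorem \ref{rate})]
Weak mixing implies $\beta\notin\mathcal N$. Take $W=4w$. Both $R_1$ and $R_2$ are at most $\sum_{x\in\U_{2w}}Y_w(x)$. By Lemmas \ref{animal} and \ref{mix} and by \eqref{vol}, the right-hand side in Proposition \ref{master} is $O(w^{d/2+1})$. The claim follows, since $P_N$ is non-increasing and bounded.
\end{proof}

Without weak mixing, the same argument only gives $\langle R_1\rangle+\langle R_2\rangle=O(w^d)$, which is the order of the left-hand side. We gain a small factor in $R_1$ from the flatness of the interface, and in $R_2$ from the monotonicity of $P_N$.

\begin{proof}[Proof (Theorem \ref{main})]
Let $\beta\notin\mathcal N$ be as in Proposition \ref{ae}, and suppose the claim is false. By a diagonal argument there is a subsequence of values of $N$ along which $P(r)=\lim P_N(r)$ exists for all $r$, and $P(\infty)=\lim_rP(r)>0$. We may assume that Proposition \ref{flat} holds along it. Fix a large $A$ and let $(w,W)$ run through the sequence of Proposition \ref{ae}. The constants below do not depend on $A$.

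Lemma \ref{animal} and \eqref{vol} give
\[
\Big\langle\sum_{x\in\U_{2w}}Y_w(x)\Big\rangle\le Cw^d,\qquad\Big\langle\sum_{x\in\U_{2w}}Y_w(x)^2\Big\rangle\le Cw^{2d-1}.
\]
By the Cauchy--Schwarz inequality, for every random $\mathcal Z\subset\U_{2w}$,
\begin{equation}\label{ui}
\langle|\mathcal Z|\rangle=o(w)\quad\Longrightarrow\quad\Big\langle\sum_{x\in\mathcal Z}Y_w(x)\Big\rangle=o(w^d).
\end{equation}

\emph{The sum $R_2$.} Fix $\varepsilon\in(0,1)$ and let
\[
\mathcal Z=\{x\in\U_{2w}:\rho(x)+\varepsilon w\le\rho'(x)\le W\}.
\]
The sites outside $\mathcal Z$ that contribute to $R_2$ have $b_x-b'_x\le\varepsilon$. They contribute at most $C\varepsilon w^d$ to $\langle R_2\rangle$.

Put $v=\lfloor\varepsilon w/10\rfloor$. Let $x\in\mathcal Z$ and let $y$ be a site of $\Gamma$ nearest to $x$, so that $\varepsilon w\le\rho'(y)\le W+2w$. Unless $y\in\X_v$, the cube $B_{5v}(y)$ contains at least $cv^{d-1}$ sites of $\Gamma$. These sites are within distance $3w$ of $x$ and satisfy $v<\rho'\le2W$. Counting pairs,
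\[
\langle|\mathcal Z|\rangle\le Cw^d\Big(e^{-c\sqrt v}+v^{1-d}\big(P(v)-P(2W)\big)\Big)=o(w),
\]
because $P$ has a limit at infinity. By \eqref{ui}, and since $\varepsilon$ is arbitrary, $\langle R_2\rangle=o(w^d)$.

\emph{The sum $R_1$.} Tile $\Z^d$ by cubes $Q$ of side $M=AW$. Let $F_Q$ be the maximum of $\sum_{x\in Q\cap\Sigma}Y_W(x)$ over all slabs $\Sigma$ of thickness $14dw$. Since $Y_W\le Y_w$, Proposition \ref{flat} and \eqref{ui} give
\[
\langle R_1\rangle\le o(w^d)+\Big\langle\sum_{Q\cap\,\U_{2w}\neq\emptyset}F_Q\Big\rangle .
\]

Each set $Q\cap\Sigma$ is contained in one of $CA^{2d}$ deterministic slabs of thickness $Cw$. Fix one of these. The sum of $Y_W$ over its intersection with $Q$ has mean at most $CA^{-1}w^dM^{d-1}$.

To bound the fluctuations of this sum, cut $Q$ into cubes of side $W$. At most $CA^{d-1}$ of them meet the slab, each in at most $CwW^{d-1}$ sites. The corresponding partial sums have $L^{4d}$ norm at most $Cw^dW^{d-1}$, and they split into a bounded number of independent families. By the Marcinkiewicz--Zygmund inequality, the centered sum has $L^{4d}$ norm at most
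\[
CA^{(d-1)/2}w^dW^{d-1}\le CA^{-1}w^dM^{d-1}.
\]

The maximum over the $CA^{2d}$ slabs costs a factor $CA^{1/2}$ in $L^{4d}$. Hence $\|F_Q\|_{4d}\le CA^{-1/2}w^dM^{d-1}$. We apply Lemma \ref{animal}, with $r=3M$, to the variables
\[
F_x=M^{-d}\sum_{Q\cap B_M(x)\ne\emptyset}F_Q .
\]
Together with \eqref{vol} this gives $\langle R_1\rangle\le CA^{-1/2}w^d+o(w^d)$.

\emph{Conclusion.} The other terms on the right-hand side in Proposition \ref{master} are $o(w^d)$, because $d\ge3$ and by Proposition \ref{ae}. So $P(\infty)\le CA^{-1/2}$ for arbitrarily large $A$. This is a contradiction.
\end{proof}

\section{Pinning of the Wulff crystal}\label{s5}

In this section $\eta\equiv+1$ and $m=(1-2\alpha^d)m_\beta$, and $\beta\notin\mathcal N$ satisfies the conclusion of Theorem \ref{main}. An event is \emph{likely} if its probability under $\E\,\nu\otimes\nu$ tends to $1$.

We locate the droplet by its barycenter. Let $\zeta$ be the Euclidean projection on the convex set $\mathcal T$ of the point
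\[
\frac1{2\alpha^dN^{d+1}}\sum_{x\in\Lambda}\Big(1-\frac{\sigma_x}{m_\beta}\Big)x .
\]
Write $\mathcal V(z,\varepsilon)$ for the event $\|\mathcal M_h/m_\beta-\chi_{z+\W}\|_{L^1}\le\varepsilon$. For $z\in\mathcal T$ it implies $|\zeta-z|\le C\varepsilon+o(1)$. So by \eqref{wulff}, for every $\varepsilon>0$ and all large $h$,
\begin{equation}\label{bary}
\mathcal V(\zeta,\varepsilon)\text{ is likely.}
\end{equation}

\subsection{No interface away from the crystal}
For $z\in\mathcal T$ put $\Sigma_z=\partial(z+\W)\cup\partial[0,1]^d$.

\begin{lemma}\label{ghost}
For every $\delta>0$, it is likely that fewer than $\delta N^{d-1}$ sites of $\Gamma$ are at distance more than $\delta N$ from $N\Sigma_\zeta$.
\end{lemma}

\begin{proof}
Fix $z\in\mathcal T$. Let $G_z$ be the event that at least $\delta N^{d-1}$ sites of $\Gamma$ are at distance more than $\delta N/2$ from $N\Sigma_z$. Put $\xi=\delta K^{-d}/4$. By \eqref{peierls} and Markov's inequality, $\Psi(G_z)\le e^{-3\xi N^{d-1}}$ with $\PP$-probability tending to $1$.

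Let $\mathcal F^q$ be the surface energy of $\W$. We use two estimates from \cite{W2}, each valid with $\PP$-probability tending to $1$. The first is Theorem 1.15, which gives
\[
\Psi(m_\Lambda\le m)\ge\exp\big(-(\mathcal F^q+\xi)N^{d-1}\big).
\]
The second is the upper bound established in Propositions 4.11--4.14. It provides $\varepsilon_z>0$ and finitely many disjoint parallelepipeds $\mathcal R_i$ within distance $\delta/4$ of $\partial(z+\W)$. For large $h$, given any configuration of the spins outside the sets $N\mathcal R_i$, the event $\mathcal V(z,\varepsilon_z)$ has conditional probability at most $\exp(-(\mathcal F^q-\xi)N^{d-1})$. The bound has this conditional form because it is a product over $i$ of suprema over the boundary conditions of $N\mathcal R_i$.

Whether a site belongs to $\Gamma$ depends only on the edges within distance $C\ell$ of it, and given $\sigma$ the edges are independent. So $\Psi(G_z\mid\sigma)$ does not depend on the spins in the sets $N\mathcal R_i$. The three bounds combine into
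\[
\nu\big(G_z\cap\mathcal V(z,\varepsilon_z)\big)\le e^{-\xi N^{d-1}}.
\]

Cover $\mathcal T$ by finitely many balls with centers $z_j$ and radii at most $\delta/2$, so small that $\|\chi_{z+\W}-\chi_{z_j+\W}\|_{L^1}\le\varepsilon_{z_j}/2$ on the $j$-th ball. The claim now follows from \eqref{bary} with $\varepsilon=\min_j\varepsilon_{z_j}/2$.
\end{proof}

\subsection{Proof of Theorem \ref{pin}}

\begin{proof}
We show that $|\zeta-\zeta'|\to0$ in probability. The theorem then follows from \eqref{bary} with $z_N(J)=\nu(\zeta)$. By compactness it is enough to show that every pair $z_0\ne z_0'$ in $\mathcal T$ has a neighborhood $O$ such that $\E\,\nu\otimes\nu((\zeta,\zeta')\in O)\to0$.

The boundaries of $z_0+\W$ and $z'_0+\W$ do not coincide inside $(0,1)^d$. If they did, the interiors of the two bodies would be distinct components of the open cube minus this common boundary. A separating hyperplane would contain the common boundary, so the two bodies would fill the cube. One of them would then contain two corners of the cube, which is impossible since $\diam\W<1$.

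After exchanging the replicas if necessary, we can thus find a closed cube $Q\subset(0,1)^d$ that is centered on $\partial(z_0+\W)$ and disjoint from $\Sigma_{z'_0}$. Choose closed cubes $Q^-,Q^+\subset Q$ in the interior and in the exterior of $z_0+\W$ respectively. Choose $O$ so that these three properties hold, with a uniform margin, for all pairs in $O$.

Under $\Psi$, given $\omega$, the clusters that are not long have independent symmetric spins and at most $C\ell^d$ sites each. By Hoeffding's inequality and \eqref{transfer}, their contribution to the total spin of $NQ^\pm$ is $o(N^d)$ in probability.

Suppose now that $(\zeta,\zeta')\in O$. By \eqref{bary}, the average spin in $NQ^\pm$ is close to $\pm m_\beta$. So, outside an event of vanishing probability, $NQ$ contains at least $cN^d$ sites of long clusters of each sign. By Lemma \ref{sep},
\[
|\Gamma\cap NQ|\ge2c_2N^{d-1}
\]
for some $c_2>0$ that depends on $Q^\pm$.

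Fix $r$. By Markov's inequality, outside an event of probability $P_N(r)/c_2$, at least $c_2N^{d-1}$ of these sites are within distance $r$ of $\Gamma'$. Then $\Gamma'$ has at least $c_2(2r+1)^{-d}N^{d-1}$ sites within distance $r$ of $NQ$. These sites are at distance of order $N$ from $N\Sigma_{\zeta'}$, which has vanishing probability by Lemma \ref{ghost}. Hence
\[
\limsup_N\E\,\nu\otimes\nu\big((\zeta,\zeta')\in O\big)\le\frac1{c_2}\limsup_NP_N(r),
\]
and the right-hand side tends to $0$ as $r\to\infty$.
\end{proof}

\end{document}
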